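\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sh}{\mathsf h}
\newcommand{\se}{\mathsf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\SO}{\mathrm{SO}}
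\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ra}{\rightarrow}

\begin{document}
\title[Mukai fourfolds of genus ten]
{Manin's conjecture for Mukai fourfolds of genus ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth Mukai fourfold of genus ten over a number field which has a rational point. The exceptional set consists of the points on rational lines, and we count these as well. The proof combines adelic mixing, a sieve based on Siegel's lemma, and the description of a $\bP^1$-bundle over the fourfold as a blow-up of a quadric.
\end{abstract}

\maketitle

\section*{Introduction}

Manin's conjecture predicts the number of rational points of bounded height on a Fano variety outside a thin set (\cite{FMT89}, \cite{Pey95}, \cite{Pey03}). In Picard rank one there are two principal techniques. The circle method applies to complete intersections of large dimension (\cite{Bir62}). Harmonic analysis and ergodic theory apply to varieties with a dense orbit: see \cite{FMT89}, \cite{CLT02}, \cite{GMO08}, and the recent work \cite{TTT26} on solvable groups, semisimple groups and a class of spherical spaces.

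In this paper we prove the conjecture for a family of Fano fourfolds of Picard rank one whose general member is neither a complete intersection nor almost homogeneous. We do use mixing, but for a group which does not act on the fourfold.

We first describe the varieties. Let $F$ be a number field with adele ring $\bA$. A \emph{Mukai fourfold of genus ten} is a smooth Fano fourfold $X$ over $F$ with
$$
\mathrm{Pic}(X_{\bar F}) = \bZ H, \qquad -K_X = 2H, \qquad H^4 = 18.
$$
By \cite{Muk89}, $X_{\bar F}$ is a hyperplane section of the adjoint variety $\Sigma \subset \bP^{13}$ of the group $\mathsf G_2$. Over $\mathbb C$ these fourfolds have one modulus, they are compactifications of $\mathbb C^4$, and all but one of them have a two-dimensional automorphism group (\cite{PZ18}). They are $F$-rational as soon as $X(F) \neq \emptyset$ (\cite{KP20}).

An adelic metric on $H$ defines a height function $\sH$ and a Tamagawa measure $\tau_X$ on $X(\bA)$, which we recall in Section~\ref{sec:heights}. For flag varieties, such as the ambient fivefold $\Sigma$, the counting problem was solved by Franke, Manin, Tschinkel and Peyre:

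\begin{theo}[\cite{FMT89}, {\cite[Section 6]{Pey95}}]
\label{theo:flag}
Let $W$ be the quotient of a semisimple $F$-group by a parabolic $F$-subgroup. Then $W$ has $O_\epsilon(B^{1+\epsilon})$ rational points of anticanonical height at most $B$. If the group is split, $\mathrm{Pic}(W) = \bZ H$ and $-K_W = \iota H$, then for every adelic metric on $H$,
$$
\#\{ P \in W(F) \mid \sH(P) \leq B\} \sim \iota^{-1}\tau_W(W(\bA))\, B^{\iota}.
$$
\end{theo}

Our main result is the corresponding statement for $X$. Let $\cT \subset X(F)$ be the set of points which lie on a line of $X$ defined over $F$. This is a thin set. Each such line $\ell$ has $\sim c_\ell B^2$ rational points of height at most $B$, with $c_\ell>0$.

\begin{theo}
\label{theo:main}
Let $X$ be a Mukai fourfold of genus ten over $F$ with $X(F) \neq \emptyset$, and fix any adelic metric on $H$.
\begin{enumerate}
\item For every continuous function $f$ on $X(\bA)$,
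$$
\lim_{B \ra \infty} \frac{1}{B^2} \sum_{\substack{P \in X(F) \setminus \cT \\ \sH(P) \leq B}} f(P) = \frac12 \int_{X(\bA)} f \rd \tau_X .
$$
\item The sum $c_{\cT} = \sum_\ell c_\ell$ converges, and $\#\{P \in \cT \mid \sH(P) \leq B\} = (c_{\cT}+o(1)) B^2$.
\end{enumerate}
\end{theo}

For $f = 1$, part (1) is Manin's conjecture with Peyre's constant. If $X$ contains one rational line, then the rational lines are Zariski dense, and Peyre's formula fails on every nonempty open subset. So the removal of a thin set is necessary, as in \cite{BHB20}. Our method gives no error term.

The proof starts from the fact that a point of $X$ is a line on a five-dimensional quadric $Q$, and that the universal line is the blow-up of $Q$ along a threefold $Z$. As in Schmidt's count of sublattices \cite{Sch68}, we count lines through their small points. This leads to points of $Q$ which lie on $Z$ modulo an ideal $\fq$ whose norm is as large as their height. Each residue class then contains a bounded number of points on average, so the classes cannot be treated one by one. However, a class determines a Kneser $\fq$-neighbor of the standard lattice, and its points become isotropic vectors of bounded length in that neighbor. The set of all $(\Nm \fq)^{5+o(1)}$ neighbors is known to equidistribute, up to spinor characters (\cite{COU01}, \cite{Che22}). We prove that the $(\Nm\fq)^{3+o(1)}$ neighbors indexed by $Z$ equidistribute on average over $\fq$. This is an analogue for $\SO_7$ of results of Hooley \cite{Hoo64} and of Kowalski and Soundararajan \cite{KS21} on the Chinese remainder theorem.

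We separate one prime of $\fq$ by the Tur\'an--Kubilius inequality, as in \cite{Kat86}. At that prime we use mixing together with the thickening argument of \cite{EM93}, in its form for functions invariant under a compact open subgroup (compare \cite[Section 2]{TT15}). This succeeds unless a reduced basis of the lattice falls into a small set modulo the prime. We exclude that possibility by Walsh's polynomial method \cite{Wal14} and an escape from subvarieties in the spirit of \cite{EMO05}. Averaging over one prime and polynomial interpolation of rational frames also appear, for compactifications of groups, in \cite[Sections 23 and 28]{TTT26}. Finally, counting functions are unbounded on the space of lattices, so we need a moment bound, as in \cite{EMM98}. We obtain it by comparing the two projections of the universal line.

The paper is organized as follows. Section~\ref{sec:lines} describes the geometry, and Section~\ref{sec:heights} introduces heights and measures. Section~\ref{sec:bounds} proves the moment bound and Section~\ref{sec:mixing} the equidistribution of neighbors. Theorem~\ref{theo:main} is deduced in Section~\ref{sec:asymptotics}. Section~\ref{sec:general} extends the result of Section~\ref{sec:mixing} to other threefolds.

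\section{The variety of lines}
\label{sec:lines}

Let $V = F^7$, with basis $e_{-3}, \dots, e_3$ and quadratic form
$$
\mathsf q(x) = x_0^2 + x_1x_{-1} + x_2x_{-2} + x_3x_{-3}.
$$
Let $(\cdot\,,\cdot)$ be the associated bilinear form, $Q \subset \bP(V)$ the quadric $\mathsf q = 0$, $L$ its hyperplane class, and $G = \SO(V)$. The split group $\mathsf G_2$ is a subgroup of $G$. Its adjoint variety $\Sigma \subset \mathrm{Gr}(2,V)$ spans $\bP(\mathfrak g_2) \subset \bP(\wedge^2 V)$ and satisfies $-K_\Sigma = 3H$ and $H^5 = 18$. The points of $\Sigma$ are lines on $Q$, and the incidence variety $\mathcal I \subset Q \times \Sigma$ is the full flag variety of $\mathsf G_2$. It is a $\bP^1$-bundle over both factors, and its fibers over $Q$ are exactly the lines of $\Sigma$ (\cite[Section 4]{LM03}).

Let $X \subset \Sigma$ be a smooth hyperplane section and $Y \subset \mathcal I$ its preimage, with projections
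$$
\pi : Y \ra X, \qquad \sigma : Y \ra Q.
$$
We identify the fiber $Y_P = \pi^{-1}(P)$ with a line on $Q$. The next result is essentially known (see \cite{KR13} for the lines on $X$), and we give a short proof.

\begin{prop}
\label{prop:geometry}
\begin{enumerate}
\item The morphism $\sigma$ is the blow-up of a smooth geometrically irreducible threefold $Z \subset Q$. Its exceptional divisor is $E = 3L - H$, and $-K_Y = 2L+H$.
\item The threefold $Z$ lies in no hyperplane, and $-K_Z = 2L$. Over $\bar F$ it is a flag variety with finitely many lines through each point.
\item The lines of $X$ are the curves $\ell_z = \pi(\sigma^{-1}(z))$ for $z \in Z$. The set $\cT = \pi(E(F))$ is thin.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cE$ be the direct image on $Q$ of $\cO_{\mathcal I}(H)$, a bundle of rank two. Comparing the two bundle structures gives $-K_{\mathcal I} = 2H+2L$ and $c_1(\cE) = 3L$. The equation of $X$ is a section of $\cE$, and we let $Z$ be its zero scheme. Locally over $Q$, the variety $Y$ is given by $f_1y_1 + f_2y_2 = 0$, where $(y_1:y_2) \in \bP^1$. Since $Y$ is smooth, $\mathrm df_1$ and $\mathrm df_2$ are independent along $Z$. So $Z$ is smooth of codimension two and $Y$ is its blow-up. As $Y_{\bar F}$ has Picard rank two, $Z_{\bar F}$ has exactly one component. Adjunction gives $-K_Z = 2L$ and $2L+H = -K_Y = 5L-E$.

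The class $L-E = H-2L$ is negative on the fibers of $\pi$, so no hyperplane contains $Z$. Write $c_2(\cE) = bL^2$ in rational cohomology. In terms of Segre classes, the relations $H^6 = 0$ and $H^5L = 18$ on $\mathcal I$ read
$$
243 - 108b + 9b^2 = 0, \qquad 2(81 - 27b + b^2) = 18.
$$
Hence $b = 3$, and $Z$ is a del Pezzo threefold of degree six. By \cite[Theorem 3.3.1]{IP99}, $Z_{\bar F}$ is $\bP(T_{\bP^2})$ or $(\bP^1)^3$, which proves (2).

The line of $\Sigma$ attached to $z \in Q$ lies in $X$ if and only if $z \in Z$. The divisor $E$ is irreducible and has degree three over $X$, so $\pi(E(F))$ is thin.
\end{proof}

\begin{lemm}
\label{lemm:forms}
Every Mukai fourfold $X$ of genus ten with $X(F) \neq \emptyset$ is isomorphic over $F$ to a hyperplane section of $\Sigma$.
\end{lemm}

\begin{proof}
Over $\bar F$ this is Mukai's theorem. Let $\cU$ be the restriction to $X_{\bar F}$ of the tautological bundle. It has no sections, because $L-H = E-2L$ is not effective. So it is stable, and hence simple. Since $L-E = K_{Y/X}$, there is an exact sequence
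$$
0 \ra \cU^* \ra \pi_*\cO_E(L) \ra \cO_X \ra 0 .
$$
The middle term depends only on $X_{\bar F}$, because $E \ra Z$ is the family of lines and $2L|_Z = -K_Z$. It has only one nonzero map to $\cO_X$ up to scalars. Thus the isomorphism class of $\cU$ is Galois invariant.

The obstruction to descending $\cU$ is a class in $\mathrm{Br}(F)$. It is killed by the dimension $2$ of the fiber at a rational point, and by $h^0(\cU^*) = 7$. So $\cU$, $V$ and $Q$ descend to $F$. The span of $X$ in $\wedge^2V = \mathfrak{so}(V)$ is a hyperplane of $\mathfrak g_2$, which generates $\mathfrak g_2$ as a Lie algebra. Hence $\mathsf G_2$ and $\Sigma$ descend too. The resulting form of $\mathsf G_2$ has a proper parabolic $F$-subgroup, so it is split.
\end{proof}

From now on $X$ is a smooth hyperplane section of $\Sigma$. Implied constants, and the constants $C$, may depend on $X$ and $F$.

\section{Heights and measures}
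\label{sec:heights}

We normalize $|\cdot|_v$ so that the product formula holds. For a finite place $v$, let $\fo_v$ be the ring of integers, $\varpi_v$ a uniformizer, and $\bF_v$ the residue field, of order $q_v$. For an archimedean place we put $\varpi_v = 1/2$ and $q_v = |2|_v$.

On $V \otimes F_v$ we use the maximum norm when $v$ is finite, and
$\|x\|_v = (2|x_0|^2 + \sum_{i \neq 0}|x_i|^2)^{[F_v:\bR]/2}$ otherwise. The stabilizer $K_v \subset G(F_v)$ of this norm acts transitively on $Q(F_v)$. Exterior powers carry the induced norms. This metrizes $L$, $H$ and $E = 3L-H$, and we use these metrics until the last step of the proof. Let $\sh$, $\sH$ and $\se = \prod_v \se_v$ be the three heights, where $\se_v = \|1_E\|_v^{-1}$. On the rational points of $Y \setminus E = Q \setminus Z$ we have
\begin{equation}
\label{eq:heights}
\sh(x)^3 = \sH(\pi (x))\, \se(x).
\end{equation}

Fix a finite set $S_0$ of places, containing those above $2$ and $\infty$, with two properties. First, outside $S_0$ the varieties $X$, $Y$, $Z$ have smooth models which induce the metrics, and whose fibers satisfy Proposition~\ref{prop:geometry}(1),(2). Second, $G(\bA) = G(F)G(F_{S_0})K^{S_0}$, where $F_S = \prod_{v \in S}F_v$ and $K^S = \prod_{v \notin S}K_v$.

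In local estimates, $\lesssim$ and $\approx$ denote inequality and equality up to a constant which is $1$ for $v \notin S_0$. Such estimates can be multiplied over all places.

Put $\dist_v(x,y) = \|x \wedge y\|_v/(\|x\|_v\|y\|_v)$. For $x \in Q(F_v)$, let $t_v(x)$ be the largest power of $q_v$ not exceeding $1/\dist_v(x, Z(F_v))$. We set $t_v = \infty$ on $Z(F_v)$, and $t_v = 1$ if $Z(F_v)$ is empty. Since $Z$ is smooth, $\se_v \approx t_v$.

For $W = X$, $Y$, $Q$ or $\bP^1$, of Picard rank $\rho$, Peyre's Tamagawa measure is
$$
\tau_W = \zeta_F^*(1)^\rho\, |\mathrm{disc}\, F|^{-\dim W/2} \prod_v \lambda_v^\rho\, \tau_{W,v}.
$$
Here $\zeta_F^*(1)$ is the residue of $\zeta_F$ at $1$, $\lambda_v$ is $1-q_v^{-1}$ at finite places and $1$ otherwise, and $\tau_{W,v}$ is the measure defined by the metric on $-K_W$. We have $\tau_{Y,v} = \se_v\tau_{Q,v}$. For $v \notin S_0$ the mass of $\tau_{W,v}$ is $\#W(\bF_v)q_v^{-\dim W}$.

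We need three standard counting results. We say that an integer of $F$ has \emph{size} at most $r$ if all its conjugates have modulus at most $r^{1/[F:\bQ]}$. There are $O(r)$ nonzero such integers.

\begin{lemm}
\label{lemm:ranktwo}
Let $\Pi$ be a two-dimensional $F$-space with an adelic norm, given by a lattice at the finite places and Euclidean or Hermitian at the others. Let $\Delta(\Pi)$ be the height of $\wedge^2\Pi$, and put $\nu(x) = \sh(x)^2/\Delta(\Pi)$ for $x \in \bP(\Pi)(F)$. Then, uniformly in $\Pi$:
\begin{enumerate}
\item We have $\min \nu \ll 1$, and $\nu(x)\nu(x') \geq 1$ for $x \neq x'$.
\item Each residue class of $\bP(\Pi)$ modulo an ideal $\fm$ contains $O(U/\Nm\fm + 1)$ points with $\nu \leq U$.
\item For $\psi \in C_c(\bR_{>0})$ we have $U^{-1}\sum_x \psi(\nu(x)/U) \ra \frac{\tau_1}{2}\int \psi(\nu) \rd\nu$ as $U \ra \infty$, provided that $\min\nu$ stays bounded below. Here $\tau_1$ is the Tamagawa volume of $\bP(\Pi)$ for the metric on $-K = \cO(2) \otimes \wedge^2\Pi$, which does not depend on $\Pi$.
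\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) consists of Minkowski's theorem and Hadamard's inequality. In (2), passing to the sublattice of index $\Nm\fm$ defined by the class reduces us to $\fm = (1)$. By reduction theory there are a basis and $a \geq 1$ such that the points in question have integral coordinates of sizes $O(a\sqrt U)$ and $O(\sqrt U/a)$. One point has second coordinate zero, and there are $O(U)$ others.

For fixed $\Pi$, part (3) follows from Theorem~\ref{theo:flag}. The spaces with $\min \nu$ bounded below come from a compact subset of $\mathrm{PGL}_2(\bA)$. On this set the sums are equicontinuous by (2), so the convergence is uniform.
\end{proof}

An element $g \in G(\bA)$ defines a twisted height on $Q(F)$ and a depth in the cusp:
$$
\sh_g(x) = \prod_v \|g_v^{-1}x\|_v, \qquad \alpha(g) = \max\Big\{1,\ \max_{x \in Q(F)} \sh_g(x)^{-1}\Big\}.
$$
By reduction theory (\cite[Chapter 5]{PR94}) we can write
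\begin{equation}
\label{eq:reduction}
g = \gamma a \omega,
\end{equation}
with $\gamma \in G(F)$ and $\omega$ in a fixed compact set. The element $a$ is trivial at the finite places, and at each archimedean place it multiplies $e_{\pm i}$ by $a_i^{\pm 1/[F:\bQ]}$, where $a_1 \geq a_2 \geq a_3 \geq 1$. Then $\sh_g(\gamma x) \asymp \sh_a(x)$ and $\alpha(g) \asymp a_1$.

\begin{lemm}
\label{lemm:isotropic}
For $r \geq 1$ we have
$$
\#\{x \in Q(F) \mid \sh_g(x) \leq r\} \ll r^5 \min\Big\{\alpha(g)^3,\ \prod_v\|\wedge^3 g_v\|_v\Big\}.
$$
\end{lemm}

\begin{proof}
The vector $\gamma(e_1 \wedge e_2 \wedge e_3)$ has height at least $1$ and twisted height $\asymp (a_1a_2a_3)^{-1}$. So the minimum is $\gg a_1a_2a_3$, and it suffices to prove the bound $r^5a_1a_2a_3$ for $g = a$.

The points have integral coordinates, with $x_i$ of size $O(ra_i)$ for $i>0$ and $O(r)$ for $i \leq 0$. Cut the range of $(x_1,x_2,x_3)$ into $O(a_1a_2a_3)$ cubes of size $r$. Fix a cube and one of the $O(r)$ values of $x_0$. Subtracting solutions with the same $(x_{-1},x_{-2},x_{-3})$, we bound the remaining count by the number of solutions of size $O(r)$ to $\sum_{i=1}^3 x_ix_{-i} = 0$. This quadric has $O(t^4)$ points of height at most $t$, and a point of height $t$ has $O(r/t)$ such representatives. So there are $O(r^4)$ solutions.
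\end{proof}

Let $[G] = G(F)\backslash G(\bA)$, with its invariant probability measure. For $\phi \in C_c(Q(\bA) \times \bR_{>0})$ put
$$
\Theta_\phi(g) = \sum_{x \in Q(F)} \phi(g^{-1}x, \sh_g(x)).
$$

\begin{lemm}[Siegel's formula]
\label{lemm:siegel}
We have $\int_{[G]} \Theta_\phi = \int \phi(x,r)\, r^5 \rd\tau_Q(x) \rd^\times r$.
\end{lemm}

\begin{proof}
The space $Q(\bA) \times \bR_{>0}$ is the adelic cone over $Q$ modulo ideles of norm one, and $G(\bA)$ acts transitively on it. The stabilizer of $e_1$ has finite volume modulo its rational points. Unfolding shows that the left side is an invariant Radon measure. So is the right side, and hence they are proportional. In particular $\{\alpha \geq A\}$ has volume $O(A^{-5})$, and $\alpha^3$ is integrable. For each $g$, Theorem~\ref{theo:flag} gives $r^{-5}\#\{\sh_g \leq r\} \ra \tau_Q(Q(\bA))/5$. By Lemma~\ref{lemm:isotropic} and dominated convergence, the constant of proportionality is $1$.
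\end{proof}

\section{Upper bounds}
\label{sec:bounds}

\subsection{A family of lattices}

A \emph{level} is a tuple $\mathbf t = (t_v)$ with $t_v \in \{1, q_v, q_v^2, \dots\}$ and $t_v = 1$ for almost all $v$. The corresponding plain letter denotes the product, so $t = \prod_v t_v$. There are $O(T)$ levels with $t \leq T$. We regard nonzero ideals as levels.

Let $s_v \in G(F_v)$ multiply $e_{\pm 1}$ by $\varpi_v^{\mp 1}$ and fix the other basis vectors.

\begin{defi}
For $t = q_v^j > 1$, choose a maximal subset of $Z(F_v)$ whose points are at mutual distance greater than $1/t$. For each of its points $z$, choose $\kappa \in K_v$ with $[\kappa e_1] = z$. Let $\mathcal N_v(t)$ be the set of the elements $\kappa s_v^j$, and call $z$ the \emph{center} of $\kappa s_v^j$. Put $\mathcal N_v(1) = \{1\}$ and
$$
\cL(\mathbf t) = \prod_v \mathcal N_v(t_v) \subset G(\bA), \qquad \cL_T = \bigcup_{t \leq T} \cL(\mathbf t).
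$$
For $g \in \cL(\mathbf t)$ we write $|g| = t$ and $\beta(g) = \min\{\alpha(g)^3, |g|\}$.
\end{defi}

We have $\#\mathcal N_v(t) \ll t^3$. For $v \notin S_0$ this number is $\#Z(\fo_v/\varpi_v^j) = t^3(1+O(q_v^{-1/2}))$. Hence, for every level $\mathbf m$,
\begin{equation}
\label{eq:size}
\#\{ g \in \cL_T \mid \mathbf m \text{ divides the level of } g\} \ll T^4m^{-4/5}.
\end{equation}
By Lemma~\ref{lemm:isotropic}, each $g \in \cL_T$ has $O(r^5\beta(g))$ points with $\sh_g \leq r$, for $r \geq 1$.

\begin{lemm}
\label{lemm:local}
Let $x \in Q(F_v)$ be represented by a vector of norm one.
\begin{enumerate}
\item If $x \notin Z$, then some $g \in \mathcal N_v(t_v(x))$ satisfies $\|g^{-1}x\|_v \lesssim 1/t_v(x)$.
\item To each $g \in \mathcal N_v(t)$ one can attach powers $u, k \geq 1$ of $q_v$, and $n \in \{1,q_v\}$ with $n \leq k$, such that
$$
uk = t, \qquad u \leq t_v(x), \qquad \|g^{-1}x\|_v \gtrsim n/u .
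$$
The number of $g$ with given $(u,k,n)$ is $\lesssim 1$ if $k = 1$, and at most $Ck^3n/q_v$ if $k>1$.
\end{enumerate}
\end{lemm}

\begin{proof}
The case $t = 1$ is trivial. Let $g = \kappa s_v^j$ have center $z$, and put $\delta = \dist_v(x,z)$. Write $\kappa^{-1}x = (\xi_1, \xi', \xi_{-1})$, where $\xi' \in F_v^5$ and $\xi_1\xi_{-1} = -\mathsf q(\xi')$. Then
$$
\|g^{-1}x\| \approx \max\{|\xi_1|/t, \|\xi'\|, t|\xi_{-1}|\}, \qquad
\delta \approx \max\{\|\xi'\|, |\xi_{-1}|\}, \qquad |\xi_{-1}| \lesssim \delta^2 .
$$
For $t = t_v(x)$ some center has $\delta \lesssim 1/t$, and (1) follows.

For (2), let $u$ be the largest power of $q_v$ with $u \leq \min\{t, 1/\delta\}$. Then $\|g^{-1}x\| \gtrsim 1/u$. Put $n = q_v$ if $v \notin S_0$ and $\|g^{-1}x\| > 1/u$, which forces $k > 1$. Put $n = 1$ otherwise. The number of centers within $1/u$ of $x$ is $O(k^3)$, and it is $\lesssim 1$ if $k = 1$.

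It remains to gain a factor $q_v$ when $v \notin S_0$ and $n = 1 < k$. In this case $|(x,z)| = |\xi_{-1}| < u^{-2}$. Write $u = q_v^i$. It suffices to show that $z$ lies in $O(q_v^2)$ classes modulo $\varpi_v^{i+1}$, since each class contains $(k/q_v)^3$ centers. If $i = 0$, then $z$ reduces into a hyperplane section of $Z$. If $i>0$, choose integral coordinates with $x = e_1$ and $z = (1, z', -\mathsf q(z'))$. As $Z$ is smooth, the residues of $\varpi_v^{-i}z'$ lie in a three-dimensional affine subspace of $\bF_v^5$. They are zeros of $\mathsf q$. Since $\bF_v^5$ has no isotropic subspace of dimension three, there are $O(q_v^2)$ of them.
\end{proof}

Thus a pair $(g,x) \in \cL_T \times Q(F)$ determines levels $\mathbf u, \mathbf k, \mathbf n$ with
\begin{equation}
\label{eq:pair}
u \leq T/k, \qquad \sh(x) \ll \sh_g(x)\,u/n .
\end{equation}
Given $x$ and these levels, there are $O(k^3w(\mathbf k, \mathbf n))$ possible $g$, where $w = \prod_{k_v>1} (Cn_v/q_v)$. For every $\epsilon>0$,
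\begin{equation}
\label{eq:w}
\sum_{\mathbf k, \mathbf n} w(\mathbf k, \mathbf n)\, k^{-\epsilon} n^{-2} = \prod_v \big(1+O_\epsilon(q_v^{-1-\epsilon})\big) < \infty .
\end{equation}
If $x \notin Z$, we put $\mathbf t(x) = (t_v(x))$ and $\mathbf d = \mathbf t(x)/\mathbf u$, and we call $(\mathbf d, \mathbf k, \mathbf n)$ the \emph{type} of the pair.

\subsection{The moment bound}

We want to bound
$$
M(T) = \sup_{1 \leq T' \leq T} \ \frac{1}{T'^4}\sum_{g \in \cL_{T'}} \beta(g)^{4/3} \ \geq 1.
$$
We first estimate points of $X$ in terms of $M$, and then $M$ in terms of points of $X$.

For each $P \in X(F)$ choose a point $x_P \in Y_P(F)$ of minimal height, and put $r(P) = \sH(P)/\sh(x_P)^2$. By Lemma~\ref{lemm:ranktwo}, $r(P) \gg 1$. Define
$$
X^\flat = \{P \in X(F) \mid x_P \in Z\} \subset \cT, \qquad X^\sharp = X(F) \setminus X^\flat .
$$
Let $\fm$ be a squarefree ideal prime to $S_0$. We denote by $N(B;\fm)$ the number of $P \in X(F)$ with $\sH(P) \leq B$ such that $Y_P \not\subset Z$, but $Y_P \subset Z$ modulo every $v \mid \fm$.

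\begin{lemm}
\label{lemm:flat}
The sum $c_{\cT}$ converges, and $X^\flat$ has $(c_{\cT}+o(1))B^2$ points of height at most $B$. At most $O(B^2R^{-1/2} + B^{3/2})$ of them satisfy $\sh(x_P) \geq R$. For some $\eta \in (0,1/5]$, the contribution of $X^\flat$ to $N(B;\fm)$ is $O(B^2\,\Nm\fm^{-\eta})$.
\end{lemm}

\begin{proof}
By Proposition~\ref{prop:geometry} and Theorem~\ref{theo:flag},
\begin{equation}
\label{eq:Z}
\#\{z \in Z(F) \mid \sh(z) \leq t\} \ll_\epsilon t^{2+\epsilon}.
\end{equation}
We have $\ell_z = \bP(\cE_z^*)$ with $\cE_z^* \subset \wedge^2V$, and $\Delta(\cE_z^*) \asymp \sh(z)^3$. So $\ell_z$ has $O(B^2\sh(z)^{-3}+1)$ points of height at most $B$. Only points $z$ with $\sh(z) \ll B^{1/2}$ can occur as $x_P$. Conversely, a point $P \in \ell_z(F)$ has $x_P = z$ as soon as $\sH(P) > \sh(z)^2$. The first two assertions follow by summing over $z$.

For the last one, recall that boundedly many lines of $Z$ modulo $v$ pass through $z$. Thus $P$ lies in at most $\prod_{v \mid \fm}C$ classes of $\ell_z$ modulo $\fm$. By Lemma~\ref{lemm:ranktwo}(2), the contribution is $\ll_\epsilon \Nm\fm^\epsilon(B^2/\Nm\fm + B^{3/2})$. It vanishes unless $\Nm\fm \ll B^C$, because one of the finitely many equations expressing $Y_P \subset Z$ is nonzero at $P$ but zero modulo $\fm$.
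\end{proof}

\begin{lemm}
\label{lemm:holder}
Let $\mathcal Q$ be a set of levels, and suppose that at most $\theta T^4$ elements of $\cL_T$ have level in $\mathcal Q$. For $r \geq 1$, the number of $x \in (Q \setminus Z)(F)$ with
$$
\mathbf t(x) \in \mathcal Q, \qquad t(x) \leq T, \qquad \sh(x) \leq r\, t(x)
$$
is $O(r^5T^4M(T)^{3/4}\theta^{1/4})$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lemm:local}(1), we have $\sh_g(x) \ll r$ for some $g \in \cL(\mathbf t(x))$. So the number is $\ll r^5\sum \beta(g)$, the sum being over $g \in \cL_T$ with level in $\mathcal Q$. Now apply H\"older's inequality.
\end{proof}

For $P \in X^\sharp$, equation \eqref{eq:heights} gives $\sh(x_P)/\se(x_P) = r(P)$ and $\se(x_P) = \sH(P)^{1/2}r(P)^{-3/2}$. If $P$ is counted by $N(B;\fm)$, then $\fm$ divides $\mathbf t(x_P)$. Apply Lemma~\ref{lemm:holder} and \eqref{eq:size} to dyadic ranges of $r(P)$. We find that the points of $X^\sharp$ with $r(P) \geq R$ contribute
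\begin{equation}
\label{eq:sharp}
O\big(B^2R^{-1}M(C_0B^{1/2})^{3/4}\,\Nm\fm^{-1/5}\big)
\end{equation}
to $N(B;\fm)$, for some constant $C_0$. When $R$ is a small constant, this accounts for all of $X^\sharp$.

\begin{lemm}
\label{lemm:pairs}
There are a constant $C_1$ and a summable function $w^*$ on the set of types with the following property. Let $A \geq A_1>0$, and assume that $N(B;\fm) \leq \Lambda B^2\,\Nm\fm^{-\eta}$ for all $\fm$ and all $B \leq C_1T^2A^{-3}$. Then the number of pairs $(g,x) \in \cL_T \times (Q \setminus Z)(F)$ of type $(\mathbf d, \mathbf k, \mathbf n)$ with $\sh_g(x) \leq 1/A$ is
$$
O_{A_1}\big(\Lambda\, T^4A^{-5}\,w^*(\mathbf d, \mathbf k, \mathbf n)\big).
$$
\end{lemm}

\begin{proof}
Let $P = \pi(x)$. We have $\se(x) \asymp ud \leq Td/k$. So \eqref{eq:heights} and \eqref{eq:pair} give
$$
\sH(P) \ll B_0 := \frac{T^2}{k^2dn^3A^3}, \qquad
\frac{\sh(x)^2}{\sH(P)} = \Big(\frac{\se(x)^2}{\sH(P)}\Big)^{1/3} \ll dnA\Big(\frac{B_0}{\sH(P)}\Big)^{1/3}.
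$$
At each $v \notin S_0$ dividing $\mathbf d$, the point $x$ reduces into $Z$. Let $\fm$ be the product of those $v$ for which all of $Y_P$ reduces into $Z$, and let $\fm'$ be the product of the others. For $v \mid \fm'$ there are at most three possible residues of $x$ on $Y_P$, because $E \cdot Y_P = 3$. We apply Lemma~\ref{lemm:ranktwo}(2) to $Y_P$. The term $+1$ can be dropped, since $\Nm\fm' \leq d$. The number of $x$ is therefore
$$
\ll \sum_{\fm, \fm'} dnA \prod_{v \mid \fm'}\frac{3}{q_v}\ \sum_P \Big(\frac{B_0}{\sH(P)}\Big)^{1/3}
\ll dnA\,\Lambda B_0^2 \prod_{v \mid \mathbf d} 4q_v^{-\eta},
$$
where the sum over $P$ was estimated by the hypothesis. The point $x$ and the type determine $\mathbf u$, so each $x$ occurs in $O(k^3w)$ pairs. This proves the bound with
$$
w^* = \frac{w(\mathbf k, \mathbf n)}{kn^5} \cdot \frac1d \prod_{v \mid \mathbf d} 4q_v^{-\eta},
$$
which is summable by \eqref{eq:w}.
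\end{proof}

\begin{prop}
\label{prop:moment}
We have $M(T) \ll 1$ and $N(B;\fm) \ll B^2\,\Nm\fm^{-\eta}$. Moreover,
\begin{equation}
\label{eq:tail}
\#\{g \in \cL_T \mid \alpha(g) \geq A\} \ll T^4A^{-4} \qquad (1 \leq A \leq T^{1/3}).
\end{equation}
\end{prop}

\begin{proof}
Fix $A_0>1$ with $C_0^2C_1 \leq A_0^3$, and let $A \geq A_0$. By Lemma~\ref{lemm:flat} and \eqref{eq:sharp}, the hypothesis of Lemma~\ref{lemm:pairs} holds with $\Lambda \ll M(T)^{3/4}$. This bounds the pairs with $\sh_g(x) \leq 1/A$ and $x \notin Z$. By \eqref{eq:pair}, \eqref{eq:Z} and \eqref{eq:w}, the number of such pairs with $x \in Z$ is
$$
\ll \sum_{\mathbf k, \mathbf n} k^3w \sum_{\mathbf u :\, u \leq T/k} \Big(\frac{u}{nA}\Big)^{2+\epsilon} \ll T^{3+\epsilon}A^{-2}.
$$
Taking $\epsilon = 1/4$, we obtain
\begin{equation}
\label{eq:both}
\#\{g \in \cL_T \mid \alpha(g) \geq A\} \ll M(T)^{3/4}T^4A^{-5} + T^{13/4}A^{-2}.
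\end{equation}
On $\cL_T$ we have $\beta^{4/3} \leq \min\{\alpha, T^{1/3}\}^4$. Summing over dyadic $A$ between $A_0$ and $T^{1/3}$ gives
$$
\sum_{g \in \cL_T}\beta(g)^{4/3} \ll T^4 + M(T)^{3/4}T^4 + T^{13/4+2/3}.
$$
This holds for all $T$, so $M(T) \ll M(T)^{3/4}$. Since $M(T)$ is finite, it is bounded. The other assertions now follow from Lemma~\ref{lemm:flat}, \eqref{eq:sharp} and \eqref{eq:both}.
\end{proof}

\section{Mixing and neighbors}
\label{sec:mixing}

In this section we fix a finite set $S \supset S_0$, on which the constants may depend. For $v \notin S$ and $y \in Q(\bF_v)$, let $g_y = \kappa s_v$, where $\kappa \in K_v$ and $\kappa e_1$ reduces to $y$. The coset $g_yK_v$ depends only on $y$, and corresponds to the Kneser neighbor in the direction $y$. These cosets partition $K_vs_vK_v$. For $y \in Z(\bF_v)$ we choose $g_y \in \mathcal N_v(q_v)$.

Let $\cF_T \subset \cL_T$ consist of the elements whose level is a squarefree ideal $\fq$ prime to $S$. For a Hecke character $\chi$ of finite order unramified outside $S$, the product $\prod_{v \notin S}(1+\chi(\varpi_v)\#Z(\bF_v)q_v^{-s})$ is $L(s-3,\chi)$ times a series which converges absolutely for $\Re(s) > 7/2$. Hence
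\begin{equation}
\label{eq:cS}
\#\cF_T \sim \frac{c_S}{4}T^4, \qquad
c_S = \zeta_F^*(1)\prod_{v \in S}\lambda_v \prod_{v \notin S}\lambda_v\Big(1+\frac{\#Z(\bF_v)}{q_v^4}\Big),
\end{equation}
and the average of $\chi(\fq)$ over $\cF_T$ tends to zero if $\chi \neq 1$.

We use mixing in the following form:

\begin{theo}[\cite{GMO08}]
\label{theo:mixing}
Let $\Phi, \Psi \in \mathsf L^2([G])$, and suppose that $\Phi$ is orthogonal to all automorphic characters. Then $\int_{[G]}\Phi(xg)\Psi(x) \rd x \ra 0$ as $g \ra \infty$ in $G(\bA)$.
\end{theo}

The aim of this section is the following result:

\begin{theo}
\label{theo:neighbors}
For every $\Phi \in C_c([G]/K^S)$ we have
$$
\frac{1}{\#\cF_T}\sum_{g \in \cF_T}\Phi(g) \ra \int_{[G]}\Phi \qquad \text{as } T \ra \infty .
$$
\end{theo}

Let $I$ be a set of places outside $S$ with $q_v \leq T^{o(1)}$ and $s(I) := \sum_{v \in I}q_v^{-1} \geq 1$. Let $\omega_I(g)$ be the number of $v \in I$ dividing the level of $g$. The function $\#\cL(\fq)/\Nm\fq^3$ has bounded mean square. So the Tur\'an--Kubilius inequality for ideals and the Cauchy--Schwarz inequality give
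\begin{equation}
\label{eq:TK}
\sum_{g \in \cF_T}|\omega_I(g) - s(I)| \ll T^4s(I)^{1/2}.
\end{equation}

\begin{defi}
Fix a compact set $\Omega \subset G(F_S)$. A \emph{frame} of $g \in G(\bA)$ is an element $\gamma \in G(F)$ with $\gamma^{-1}g \in \Omega \times K^S$. For each $g$ which has a frame we choose one, and denote it by $\gamma(g)$.
\end{defi}

Any condition on $\gamma(g)$ is understood to include its existence. Constants in the next three statements may depend on $\Omega$. These statements show that frames avoid, in turn, cosets of subgroups, hypersurfaces, and small sets modulo primes.

\begin{lemm}
\label{lemm:subgroups}
Let $v \notin S$ and $q = q_v$. Let $g_0 \in \cF_T$ have level prime to $v$, and suppose that $\alpha(g_0) \leq q^{1/200}$. Let $\gamma J$ be a coset of a proper algebraic subgroup $J \subset G_{\bar F}$. Then, uniformly in these data,
$$
\#\{y \in Z(\bF_v) \mid \gamma(g_0g_y) \in \gamma J\} \ll q^{5/2}.
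$$
\end{lemm}

\begin{proof}
Call this set $\mathcal C$, and write $\gamma_y = \gamma(g_0g_y)$. We have $\gamma_y \in g_yK_v$. Define $y^* \in Q(\bF_v)$ by $\gamma_y^{-1} \in g_{y^*}K_v$. Up to units, $\varpi_v\gamma_y$ and $\varpi_v\gamma_y^{-1}$ reduce to the maps $x \mapsto (y^*,x)y$ and $x \mapsto (y,x)y^*$.

We claim that the fibers of $y \mapsto y^*$ have $O(q^{1/2})$ elements. If $y^* = y'^*$, then $\delta = \gamma_{y'}\gamma_y^{-1}$ lies in $K_v$, so $g_0^{-1}\delta g_0 \in \Omega^{-1}\Omega \times K^S$. Write $g_0 = \gamma_0a\omega$ as in \eqref{eq:reduction}. Then each of the $49$ entries of $\gamma_0^{-1}\delta\gamma_0$ takes $O(\alpha(g_0)^2)$ values. Since $\alpha(g_0)^{98} \leq q^{1/2}$, the claim follows.

Next, every subset $\mathcal C' \subset \mathcal C$ with more than $Cq^{5/2}$ elements contains $y, y'$ with
\begin{equation}
\label{eq:generic}
(y,y') \neq 0, \qquad (y^*,y'^*) \neq 0 .
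\end{equation}
Indeed, choose at most seven $y_i \in \mathcal C'$ such that the $y_i^*$ span the same space as all the $y^*$ with $y \in \mathcal C'$. If $y^*$ is orthogonal to every $y_i^*$, it lies in the radical of this space, which has dimension at most three. This happens for $O(q^{5/2})$ points $y$. Only $O(q^2)$ points of $Z(\bF_v)$ are orthogonal to some $y_i$. Any other $y$ satisfies \eqref{eq:generic} with some $y' = y_i$.

For such a pair put $\delta = \gamma_{y'}\gamma_y^{-1}$, an element of $J' = \gamma J\gamma^{-1}$. Up to a unit, $\varpi_v^2\delta$ reduces to $x \mapsto (y,x)y'$, which has nonzero trace. Also $\|\wedge^2\delta\|_v \leq q^2$. Therefore $\delta$ has exactly one eigenvalue of $v$-adic absolute value greater than $1$.

Suppose now that $\#\mathcal C/q^{5/2}$ is large, and work over $\bar F_v$. Let $W \neq 0, V$ be a $J'$-invariant subspace, with reduction $\bar W$. Remove from $\mathcal C$ the $O(q^2)$ points lying in $\bar W \cup \bar W^\perp$, and choose a pair \eqref{eq:generic} among the rest. The map $x \mapsto (y,x)y'$ does not preserve $\bar W$, a contradiction. So $J'$ acts irreducibly.

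Let $J^0$ be the identity component of $J'$. It contains a power of $\delta$, so it is nontrivial. By Clifford's theorem, and since $7$ is prime, either $J^0$ is irreducible, or it is a torus whose weights are all conjugate under $J'$. The second case is impossible, because every torus of $\SO_7$ has a zero weight. A proper connected irreducible subgroup of $\SO_7$ is $\mathsf G_2$ or the principal $\mathrm{PGL}_2 \subset \mathsf G_2$, up to conjugacy. Its elements have eigenvalues $1, \mu_1^{\pm1}, \mu_2^{\pm1}, \mu_3^{\pm1}$ with $\mu_1\mu_2\mu_3 = 1$. No positive power of $\delta$ has this form, and we have a contradiction.
\end{proof}

\begin{prop}
\label{prop:escape}
Let $f$ be a polynomial in the matrix entries, of degree $D \leq \exp((\log T)^{1/3})$, which does not vanish identically on $G$. Then, uniformly in $f$,
$$
\#\{g \in \cF_T \mid f(\gamma(g)) = 0\} = o(T^4).
$$
\end{prop}

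\begin{proof}
For $0 \leq d \leq 20$, let $I_d$ be the set of places with
$$
(\log T)^{(90-2d)/100} \leq \log q_v \leq (\log T)^{(91-2d)/100}.
$$
Call $g \in \cF_T$ \emph{good} if, for each $v \in \bigcup I_d$ dividing its level, the element obtained by deleting the $v$-component of $g$ has $\alpha \leq q_v^{1/200}$. By \eqref{eq:tail}, the number of elements which are not good is
$$
\ll \sum_{v \in \bigcup I_d} q_v^3\,(T/q_v)^4\,q_v^{-1/50} = o(T^4).
$$
Since $s(I_d) \ra \infty$, inequality \eqref{eq:TK} allows us to discard the levels which have no prime factor in some $I_d$. Fix one of the remaining levels $\fq$, with prime factors $v_d \in I_d$, and put $q_d = q_{v_d}$. For a subvariety $W \subset G_{\bar F}$, let $\mu(W)$ be the proportion of $g \in \cL(\fq)$ which are good and satisfy $\gamma(g) \in W$.

Put $D_{20} = D\deg G$ and $D_{d-1} = D_d^2$. Let $m_d$ be the supremum of $\mu(W)$ over irreducible $W$ of dimension at most $d$ and degree at most $D_d$, and let $m_{-1} = 0$. We claim that
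\begin{equation}
\label{eq:induction}
m_d^2 \ll q_d^{-1/2} + q_d^{98}D_d^2\,m_{d-1} \qquad (0 \leq d \leq 20).
\end{equation}
Take such a $W$. Choose $g, g' \in \cL(\fq)$ at random, equal away from $v_d$ and independent at $v_d$. By Cauchy--Schwarz, with probability at least $\mu(W)^2$ both are good and have their frames in $W$. In that event $c = \gamma(g)^{-1}\gamma(g')$ is bounded at $S$, has norm at most $q_d^2$ at $v_d$, and is integral elsewhere. So it belongs to a fixed set of $O(q_d^{98})$ matrices.

The group $J = \{c \mid Wc = W\}$ has dimension at most $20 < \dim G$. By Lemma~\ref{lemm:subgroups}, the case $c \in J$ has probability $O(q_d^{-1/2})$. If $c \notin J$, then $\gamma(g') \in W \cap Wc$. By B\'ezout's theorem, this set has at most $D_d^2$ components, each of degree at most $D_d^2$ and dimension less than $d$. Summing over $c$ proves \eqref{eq:induction}.

For large $T$, the number $q_{d-1}$ exceeds any fixed power of $q_dD_d$. By induction, $m_d \ll q_d^{-1/4}$. Hence $\mu(\{f = 0\}) \leq D_{20}m_{20} = o(1)$, uniformly in $\fq$.
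\end{proof}

\begin{prop}
\label{prop:sieve}
Let $(\log T)^{23} \leq R \leq \exp((\log T)^{1/3})$, and let $I$ be the set of places with $R \leq q_v < 2R$. For each $v \in I$, let $\mathcal B_v \subset G(\bF_v)$ have $O(q_v^{20})$ elements. Then the number of pairs $(g,v) \in \cF_T \times I$ such that the level of $g$ is prime to $v$ and $\gamma(g)$ reduces into $\mathcal B_v$ is $o(T^4\,\#I)$, uniformly in $R$ and the $\mathcal B_v$.
\end{prop}

\begin{proof}
We have $\#I \asymp R/\log R$. Put $D = R^{21/22}$. Choose $21$ matrix entries which are algebraically independent on $G$. There are $\asymp D^{21}$ monomials of degree at most $D$ in these entries. The values of an integer polynomial on all the sets $\mathcal B_v$ can be prescribed in at most
$$
\prod_{v \in I} q_v^{\#\mathcal B_v} = \exp(O(R^{21})) = \exp(O(D^{22}))
$$
ways. By the pigeonhole principle, some nonzero integer combination $f$ of our monomials, with coefficients at most $\exp(O(D))$, vanishes on every $\mathcal B_v$.

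By Proposition~\ref{prop:escape} we may discard those $g$ with $f(\gamma(g)) = 0$. For the others, $f(\gamma(g))$ is a nonzero element of $F$ of height $T^{O(D)}$, because $\gamma(g)$ has height $O(T)$. By the product formula it reduces to zero at $O(D\log T/\log R)$ places of $I$. This is $o(\#I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:neighbors}]
The automorphic characters of $G(\bA)$ trivial on $K^S$ are the composites of the spinor norm with the Hecke characters $\chi$ unramified outside $S$ such that $\chi^2 = 1$. There are finitely many of them. Such a character takes the value $\chi(\fq)$ on $\cL(\fq)$, so the conclusion of the theorem holds for it. After subtracting a combination of characters, it remains to show that $\sum_{\cF_T}\Phi = o(T^4)$ when $\Phi$ is bounded, right uniformly continuous, $K^S$-invariant and orthogonal to all characters.

Let $\Phi_v(x)$ be the average of $\Phi(xg_y)$ over $y \in Q(\bF_v)$. If $\Psi$ is $K^S$-invariant, then $\int\Phi_v\Psi = \int\Phi(xs_v)\Psi(x) \rd x$. By Theorem~\ref{theo:mixing}, $\Phi_v \ra 0$ weakly as $q_v \ra \infty$. The $\Phi_v$ are $K^S$-invariant, and they are equicontinuous because $G(F_S)$ commutes with every $g_y$. Hence $\Phi_v \ra 0$ pointwise.

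Fix $\epsilon>0$. By \eqref{eq:tail} we can choose $\Omega$ so that, for large $T$, all but $\epsilon T^4$ elements of $\cF_T$ have a frame. Choose $\omega_1, \dots, \omega_m \in \Omega$ such that for each $\omega \in \Omega$ there is an $i$ with $\sup_x|\Phi(x\omega) - \Phi(x\omega_i)| \leq \epsilon$. The functions
$$
\varphi_{v,i}(y) = \Phi(\omega_ig_y) - \Phi_v(\omega_i)
$$
on $Q(\bF_v)$ are uniformly bounded and have mean zero. Let $\mathcal B_v$ be the set of $\kappa \in G(\bF_v)$ such that
$$
\Big|\frac{1}{\#Z(\bF_v)}\sum_{y \in Z(\bF_v)}\varphi_{v,i}(\kappa^{-1}y)\Big| > \epsilon
$$
for some $i$. The group $G(\bF_v)$ is transitive on pairs of non-orthogonal points of $Q(\bF_v)$. Orthogonal pairs have density $O(1/q_v)$, both in $Q(\bF_v)^2$ and in $Z(\bF_v)^2$. So the mean square over $\kappa$ of the left side is $O(1/q_v)$, and $\#\mathcal B_v \ll_\epsilon q_v^{20}$.

Let $g \in \cF_T$ have level prime to $v$ and frame $\gamma$, and let $\omega \in \Omega$ be the $S$-component of $\gamma^{-1}$. Then
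$$
\Phi(gg_y) = \Phi(\gamma^{-1}gg_y) = \Phi(\omega\, g_{\gamma^{-1}y}).
$$
If $q_v$ is large and $\gamma$ does not reduce into $\mathcal B_v$, it follows that
\begin{equation}
\label{eq:oneprime}
\Big|\sum_{y \in Z(\bF_v)}\Phi(gg_y)\Big| \leq 3\epsilon\,\#Z(\bF_v).
\end{equation}

Now let $I$ be the union of the blocks $R \leq q_v < 2R$, where $R$ runs over the powers of two between $(\log T)^{23}$ and $\exp((\log T)^{1/4})$. Then $s(I) \ra \infty$, and \eqref{eq:TK} gives
$$
\sum_{g \in \cF_T}\Phi(g) = \frac{1}{s(I)}\sum_{v \in I}\ \sum_{\substack{g \in \cF_{T/q_v} \\ g_v = 1}}\ \sum_{y \in Z(\bF_v)}\Phi(gg_y) + o(T^4).
$$
On each block apply Proposition~\ref{prop:sieve}, with $T/R$ in place of $T$. It shows that \eqref{eq:oneprime} fails for at most $(\epsilon+o(1))(T/R)^4$ elements $g$, on average over $v$ in the block. So the triple sum is $O((\epsilon+o(1))T^4s(I))$, with an implied constant independent of $\epsilon$. Letting $\epsilon \ra 0$ completes the proof.
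\end{proof}

\section{Asymptotic formulae}
\label{sec:asymptotics}

\subsection{Points on the blow-up}

We first count the points of $Y$ for which $\sh$ and $\se$ are comparable. This is a count with all the heights prescribed, in the sense of \cite{Pey21}.

\begin{theo}
\label{theo:Y}
For every $\psi \in C_c(Y(\bA) \times \bR_{>0}^2)$ we have
$$
\lim_{T \ra \infty}\frac{1}{T^4}\sum_{x \in (Q \setminus Z)(F)}\psi\Big(x, \frac{\sh(x)}{\se(x)}, \frac{\se(x)}{T}\Big)
= \int\psi(x,r,t)\,r^5t^4 \rd\tau_Y(x) \rd^\times r \rd^\times t .
$$
\end{theo}

\begin{proof}
By Lemma~\ref{lemm:holder} and Proposition~\ref{prop:moment}, the sum has $O(T^4)$ nonzero terms. By uniform approximation we may assume that $\psi$ depends on only finitely many components of $x$. Let $S \supset S_0$ contain the corresponding places. We write $\epsilon_S$ for a quantity which is independent of $T$ and tends to zero as $S$ grows.

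We use Lemma~\ref{lemm:holder} and \eqref{eq:size} twice. First, the points for which $\mathbf t(x)$ is not squarefree outside $S$ contribute at most $\epsilon_ST^4$, since $\sum_vq_v^{-8/5}$ converges. Second, for fixed $S$, the points with $t_v(x)$ very large for some $v \in S$ contribute an arbitrarily small multiple of $T^4$. Also $E(F_v)$ has measure zero. At the cost of $\epsilon_S$ on each side, we may therefore multiply $\psi$ by a continuous cutoff with compact support in $(Q \setminus Z)(F_S)$ and values in $[0,1]$.

Put $\se_S = \prod_{v \in S}\se_v$ and $\phi_t(x,r) = \psi(x_S,\, r/\se_S(x),\, t\,\se_S(x))$. Consider
$$
\mathcal S(T) = \sum_g\Theta_{\phi_{|g|/T}}(g)
= \sum_g\sum_{x \in Q(F)}\psi\Big(x_S, \frac{\sh_g(x)}{\se_S(x)}, \frac{|g|\,\se_S(x)}{T}\Big),
$$
where $g$ runs over the union of all the $\cF_{T'}$. Given a pair $(g,x)$ which contributes, use Lemma~\ref{lemm:local}(1) to fill in the components of $g$ at $S$. We obtain $\tilde g \in \cL_{CT}$ with $\sh_{\tilde g}(x) \leq C$, where $C$ depends on $\psi$ but not on $S$. By Lemma~\ref{lemm:pairs} and Proposition~\ref{prop:moment}, the pairs $(\tilde g,x)$ whose type is nontrivial outside $S$ contribute at most $\epsilon_ST^4$.

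For the remaining pairs, $g_v$ has level $t_v(x)$ at each $v \notin S$, and its center is congruent to $x$ if $t_v(x)>1$. Thus $|g|\,\se_S(x) = \se(x)$ and $\sh_g(x) = \sh(x)/|g|$. Each $x$ with $\mathbf t(x)$ squarefree outside $S$ arises from exactly one such $g$. So $\mathcal S(T)$ differs from the sum in the theorem by at most $\epsilon_ST^4$.

The function $\Theta_{\phi_t}(g)$ is continuous in $(t,g)$, is $K^S$-invariant, and vanishes for $t$ outside a compact set. On our family it is $O(\beta(g))$, and hence uniformly integrable by Proposition~\ref{prop:moment}. Theorem~\ref{theo:neighbors}, \eqref{eq:tail}, \eqref{eq:cS} and Lemma~\ref{lemm:siegel} now give
$$
\frac{\mathcal S(T)}{T^4} \ra c_S\int_0^\infty t^4\int_{[G]}\Theta_{\phi_t} \rd^\times t
= c_S\int\psi(x_S,r,t)\,r^5t^4\,\se_S(x) \rd\tau_Q(x) \rd^\times r \rd^\times t .
$$
The images of $c_S\se_S\tau_Q$ and of $\tau_Y$ on $(Q \setminus Z)(F_S)$ are proportional, with ratio
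$$
\prod_{v \notin S}\Big(1+\frac{\#Z(\bF_v)}{q_v^4}\Big)\frac{\#Q(\bF_v)}{\#Y(\bF_v)} .
$$
Since $\#Y(\bF_v) = \#Q(\bF_v) + q_v\#Z(\bF_v)$, each factor is $1+O(q_v^{-2})$. Letting $S$ grow proves the theorem.
\end{proof}

\subsection{Points on the fourfold}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $f \in C(X(\bA))$ and $\psi_1, \psi_2 \in C_c(\bR_{>0})$, with $\frac{\tau_1}{2}\int\psi_2(\nu) \rd\nu = 1$. For $U \geq 1$ put
$$
n_U(P) = \frac1U\sum_{x \in Y_P(F) \setminus Z}\psi_2\Big(\frac{\nu(x)}{U}\Big), \qquad \nu(x) = \frac{\sh(x)^2}{\sH(P)} .
$$
We apply Theorem~\ref{theo:Y} with $T = B^{1/2}$. By \eqref{eq:heights}, $\nu = 1/r$ and $b := \sH/B = r^3t^2$, so
$$
r^5t^4 \rd^\times r \rd^\times t = \tfrac12\, b^2 \rd\nu \rd^\times b .
$$
Moreover $\pi_*\tau_Y = \tau_1\tau_X$, because $-K_Y = 2H + (2L-H)$ as metrized bundles. Hence, for each $U$,
\begin{equation}
\label{eq:weighted}
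\frac{1}{B^2}\sum_{P \in X(F)}f(P)\,\psi_1\Big(\frac{\sH(P)}{B}\Big)\,n_U(P)
\ra \int f \rd\tau_X\int\psi_1(b)\,b^2 \rd^\times b .
\end{equation}

We now remove the weight. By Lemma~\ref{lemm:ranktwo}(2), $n_U \ll 1$. If $P \in X^\flat$ contributes to \eqref{eq:weighted}, then $\sh(x_P)^2 \gg B/U$ by Lemma~\ref{lemm:ranktwo}(1). By Lemma~\ref{lemm:flat} there are $o(B^2)$ such points. By \eqref{eq:sharp}, the points of $X^\sharp$ with $r(P) \geq R$ contribute $O(B^2/R)$, with or without the weight. For the other $P \in X^\sharp$, the line $Y_P$ meets $Z$ in at most three points, and Lemma~\ref{lemm:ranktwo}(3) shows that $n_U(P) \ra 1$ uniformly as $U \ra \infty$. Let $B$, then $U$, then $R$ tend to infinity. We conclude that \eqref{eq:weighted} holds with $n_U$ replaced by the characteristic function of $X^\sharp$.

Thus the pairs $(P, \sH(P)/B)$ with $P \in X^\sharp$ equidistribute with respect to $\tau_X \otimes b^2\,\mathrm d^\times b$. Changing the metric multiplies $\sH$ by a positive continuous function $\varphi$ on $X(\bA)$, and $\tau_X$ by $\varphi^{-2}$. So the same statement holds for every adelic metric, with the same set $X^\sharp$. The count of $X^\flat$ in Lemma~\ref{lemm:flat} also holds for every metric, by the same summation over $z$. Since $X^\sharp$ has $O(B^2)$ points of height at most $B$, we may let $\psi_1$ approach the characteristic function of $(0,1]$. This gives
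\begin{equation}
\label{eq:final}
\frac{1}{B^2}\sum_{P \in X^\sharp,\ \sH(P) \leq B}f(P) \ra \frac12\int f \rd\tau_X .
\end{equation}

Finally, by \cite[Theorem 3.6.2]{Ser08} there is a $c<1$ such that, for infinitely many $v$, the image of $\cT$ in $X(\bF_v)$ has density at most $c$. So the closure of $\cT$ in $X(\bA)$ has $\tau_X$-measure zero. By \eqref{eq:final}, $\cT \cap X^\sharp$ has $o(B^2)$ points of height at most $B$. Since $X(F) \setminus \cT = X^\sharp \setminus \cT$ and $\cT = X^\flat \cup (\cT \cap X^\sharp)$, both assertions follow.
\end{proof}

\section{Generalizations}
\label{sec:general}

Section~\ref{sec:mixing} does not use the fourfold $X$, except through the estimate \eqref{eq:tail}. That estimate enters twice: it shows that most elements have a frame, and that most elements are good in the proof of Proposition~\ref{prop:escape}. In both places any positive exponent suffices. The family $\cF_T$ can be defined for other threefolds in $Q$, and the same proof gives the following criterion:

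\begin{theo}
Let $Z \subset Q$ be any smooth geometrically irreducible threefold which lies in no hyperplane, and let $S$ be sufficiently large. Suppose that for some $\theta>0$,
$$
\#\{g \in \cF_T \mid \alpha(g) \geq A\} \ll T^4A^{-\theta} \qquad (1 \leq A \leq T^\theta).
$$
Then $\cF_T$ equidistributes in $[G]/K^S$ as $T \ra \infty$.
\end{theo}

\end{document}
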